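\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\pt}{\mathfrak{p}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\rSW}{\overline{SW}}
\newcommand{\Pic}{\mathrm{Pic}_G}

\begin{document}

\setlength\parskip{0.5em plus 0.1em minus 0.2em}

\title[Smooth actions on $K3$]{The theorems of Nikulin and Mukai for smooth actions on $K3$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We classify the finite groups which act smoothly on the $K3$ surface and trivially on $H^+$. They are precisely the groups in Mukai's classification of symplectic automorphism groups, namely the subgroups of the Mathieu group $M_{23}$ with at least five orbits. The numbers of fixed points and the action on rational cohomology are the same as in the holomorphic case. No invariant complex, symplectic or almost complex structure is assumed. It follows that every finite group of diffeomorphisms of $K3$ is an extension of a finite subgroup of $SO(3)$ by one of Mukai's groups. The main tool is a quadratic relation between the reduced Seiberg--Witten invariants of a $\Z_p$-action, which we obtain by localisation on a moduli space of non-abelian monopoles with two spinors.
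\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that the classification of finite symplectic automorphism groups of $K3$ surfaces is a fact about the underlying smooth $4$-manifold. An automorphism of a complex $K3$ surface $X$ is called symplectic if it fixes the holomorphic $2$-form. For a finite group $G$ of automorphisms this says that $b_+(X)^G = 3$, where $b_+(X)^G$ is the dimension of the invariant part of the space $H^+(X)$ of harmonic self-dual $2$-forms of an invariant metric. Nikulin \cite{nik} proved that a non-trivial symplectic automorphism of finite order has order $n \le 8$ and exactly
\[
\varepsilon(n) = \frac{24}{n \prod_{p | n} (1+1/p)}
\]
fixed points. Mukai \cite{muk} proved that a finite group acts symplectically on some $K3$ surface if and only if it is isomorphic to a subgroup of $M_{23}$ with at least five orbits on the $24$ points permuted by $M_{24}$. We call these the {\em Mukai groups}. The largest has order $960$.

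The condition $b_+(X)^G = 3$ makes sense for any smooth action, and one can ask whether the same conclusions hold. For locally linear actions they fail badly, since Edmonds \cite{ed1} constructed homologically trivial locally linear $\Z_p$-actions for all odd primes $p$. For smooth actions the case of involutions was settled by Bryan \cite{bry}. In odd order, Seiberg--Witten theory excludes many locally linear actions \cite{fan,ln,bar} but leaves many others. Sharper results have required an invariant geometric structure. Chen and Kwasik \cite{ck1,ck2} treated actions preserving a symplectic form, using pseudoholomorphic curves. Baraglia \cite{bar2} recently studied actions of prime order preserving an almost complex structure with $c_1 = 0$. As noted in \cite{bar2}, even the existence of homologically trivial actions was unresolved. The related Nielsen realisation problem is studied in \cite{bk,fl}.

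\subsection{Main results}

All group actions are smooth and effective.

\noindent {\bf Actions which are trivial on $H^+$.}

\begin{theorem}\label{thm:main}
Let $X$ be a $K3$ surface and let $G$ be a finite group acting on $X$ with $b_+(X)^G = 3$.
\begin{itemize}
\item[(1)]{Every $g \in G \setminus \{1\}$ has order $n \le 8$ and exactly $\varepsilon(n)$ fixed points. The stabiliser of any point $y$ acts trivially on $\wedge^+ T_y X$, that is, it is a subgroup of $SU(2)$.}
\item[(2)]{$G$ is a Mukai group. Thus $G$ acts by symplectic automorphisms on a complex $K3$ surface $X'$. Moreover $H^2(X ; \Q) \cong H^2(X' ; \Q)$ as representations of $G$.}
\end{itemize}
\end{theorem}

Every Mukai group occurs, so this is a complete list of the groups in question.

\noindent {\bf Arbitrary actions.}

\begin{corollary}\label{cor:all}
Let $G$ be any finite group acting on a $K3$ surface $X$. Then $G$ acts faithfully on $H^2(X;\Z)$ and there is an exact sequence
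\[
1 \to G_0 \to G \to SO(3)
\]
in which $G_0$, the kernel of the action on $H^+(X)$, is a Mukai group. In particular $|G| \le 132 \cdot 960$. The finite simple groups which act on $X$ are exactly $\Z_p$ for primes $p \le 19$, $A_5$, $A_6$ and $PSL(2,7)$.
\end{corollary}

\noindent {\bf Integral cohomology.}

\begin{theorem}\label{thm:int}
In Corollary \ref{cor:all}, suppose that $b_+(X)^G > 0$ and that $G_0$ has no non-trivial normal subgroup of odd order. Then $G$ acts holomorphically on a complex $K3$ surface $X'$. If $G = G_0$, then $X'$ can be chosen so that there is a $G$-equivariant isometry $H^2(X;\Z) \cong H^2(X';\Z)$.
\end{theorem}

We do not know whether the hypothesis on normal subgroups can be removed from Theorem \ref{thm:int}. Note also that we classify groups, not actions up to smooth conjugacy.

\noindent {\bf $\Z_p$-actions.} The results above are deduced from the following one. By a homotopy $K3$ surface we mean a smooth $4$-manifold homeomorphic to $K3$, oriented so that $b_+ = 3$.

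\begin{theorem}\label{thm:zp}
Let $p$ be an odd prime and let $X$ be a homotopy $K3$ surface on which the spin structure is the one and only spin$^c$-structure with $SW(X,\s) \neq 0 \pmod p$. Suppose $\Z_p$ acts on $X$, trivially on $H^+(X)$. Then every fixed point is isolated and has weights of the form $(\alpha , -\alpha)$.
\end{theorem}

\noindent {\bf A quadratic relation.} Our starting point is Baraglia's localisation formula \cite{bar}, which expresses $SW(X,\s)$ mod $p$ linearly in terms of the reduced Seiberg--Witten invariants of the action. We show that the reduced invariants also satisfy quadratic relations (Theorem \ref{thm:quad}). Theorem \ref{thm:zp} follows by applying these relations to $X$ and to its equivariant blow-ups.

The relations come from a non-abelian monopole equation with a circle symmetry, an idea due to Pidstrigach--Tyurin \cite{pt} and Okonek--Teleman \cite{ot}. It was used to constrain Seiberg--Witten invariants in \cite{fklm}. Our equation has two spinors and an extra abelian gauge field. The abelian field removes the instantons from the fixed locus, by the mechanism behind Zentner's vanishing result \cite{zen}, and what remains consists of products of two Seiberg--Witten moduli spaces. The lower strata of the compactification are handled cohomologically, so no gluing theory for the non-abelian equations is needed. The final step is modelled on the use of small instantons at fixed points by Hambleton and Lee \cite{hl}.

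\subsection{Structure of the paper}

Section \ref{sec:red} recalls the reduced invariants and states the quadratic relation. Section \ref{sec:mon} introduces the monopole equations and their moduli spaces. The relation is proved in Section \ref{sec:loc}. In Section \ref{sec:zp} we apply it to prove Theorem \ref{thm:zp}. The passage to arbitrary finite groups occupies Section \ref{sec:groups}.

\section{Reduced Seiberg--Witten invariants}\label{sec:red}

In Sections \ref{sec:red}--\ref{sec:zp}, $X$ is a closed, oriented, simply connected, smooth $4$-manifold with $b_+(X) = 3$, $p$ is an odd prime and $G = \Z_p$ acts on $X$, trivially on $H^+(X)$. Fix an invariant metric. For any periodic diffeomorphism $g$ which is trivial on $H^+(X)$, the Lefschetz number and the $g$-signature satisfy
\begin{equation}\label{equ:eight}
\chi(X^g) + \sigma(g) = 8.
\end{equation}
In particular $X^G$ is non-empty.

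\subsection{Notation}

Fix a generator of $G$ and let $\C_j$, $j \in \Z_p$, be the representation of weight $j$. Let $\Pic$ be the group of equivariant line bundles on $X$, written additively. Its torsion subgroup consists of the {\em characters} $j \in \Z_p$ and the quotient is $H^2(X;\Z)^G$. For $u \in \Pic$ and $y \in X^G$ we write $u_y \in \Z_p$ for the weight of $u$ at $y$. Products such as $u^2$ denote intersection numbers on $X$.

An {\em equivariant spin$^c$-structure} $\s$ is a spin$^c$-structure together with a lift of the action. These form a torsor for $\Pic$. Let $D(\s) = \sum_j d_j \C_j$ be the equivariant index of the Dirac operator and set
\[
d(\s) = 2 \dim D(\s) - 4, \qquad \bar d(\s) = 2d_0 - 4.
\]
These are the expected dimensions of the Seiberg--Witten moduli space and of the moduli space of $G$-invariant solutions. We have $d(\s+u) = d(\s) + c_1(\s) u + u^2$. The invariant solutions define the reduced invariant $\rSW(\s) \in \Z$ \cite[\textsection 6]{bar}. We call $\s$ {\em basic} if $\rSW(\s) \neq 0 \pmod p$. The set of basic structures is finite and closed under charge conjugation, and its members have $\bar d \ge 0$. Put
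\[
w(\s) = \rSW(\s) \prod_{j \neq 0} j^{-d_j} \in \Z_p.
\]
We need one case of the localisation formula \cite[\textsection 6.6]{bar}. If an invariant spin$^c$-structure has $d=0$ and each of its basic lifts has $\bar d = 0$, then its ordinary Seiberg--Witten invariant satisfies
\begin{equation}\label{equ:loc}
SW = \sum_{\text{lifts } \s} w(\s) \pmod p.
\end{equation}

\subsection{Blow-ups}\label{sec:blow}

Let $y \in X^G$. Choose complex coordinates near $y$, compatible with the orientation, in which $G$ acts linearly with weights $(\alpha , \beta)$. Let $\widehat X$ be the blow-up at $y$ and $e$ the equivariant line bundle of the exceptional divisor. Near $y$, an equivariant spin$^c$-structure $\s$ is the canonical one twisted by a character $\nu$. We extend it to $\hat\s$ on $\widehat X$ by the same description. Every equivariant spin$^c$-structure on $\widehat X$ has the form $\hat\s + ke$. For $m \ge 0$ let $J_m = \sum_{i,j \ge 0, \, i+j < m} \C_{-i\alpha - j\beta}$. Excision and the usual computation for complex surfaces give
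\begin{equation}\label{equ:blow}
D(\hat\s - me) = D(\s) - \C_\nu J_m, \qquad D(\hat\s + (m+1)e) = D(\s) - \C_{\nu + \alpha + \beta} \overline{J}_m.
\end{equation}
We can also blow up a free orbit. Then $e$ denotes the sum of the $p$ exceptional divisors, $e^2 = -p$, and $D(\s) - D(\hat\s + ke)$ is $k(k-1)/2$ times the regular representation.

In both cases the Bauer--Furuta map of $\widehat X$ is the smash product of that of $X$ with a monopole map having $H^+ = 0$ \cite[\textsection 8]{bar}. Restricting to $G$-fixed points gives the blow-up formula
\begin{equation}\label{equ:blowsw}
\rSW(\hat\s + ke) = \rSW(\s) \quad \text{whenever } \bar d(\hat\s + ke) \ge 0.
\end{equation}

\subsection{The quadratic relation}

For $\ell \in \Pic$ let $I(\ell)$ be the equivariant index of $d^* + d^+ : \Omega^1(\ell) \to \Omega^0(\ell) \oplus \Omega^+(\ell)$. Thus $I(0) = -4$. Given equivariant spin$^c$-structures $\s_1, \s_2$, define a virtual representation
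\[
R(\s_1 , \s_2 , \ell) = \overline{D(\s_1 - \ell)} + D(\s_2 + \ell) + I(\ell).
\]
Adding a character $j$ to $\ell$ multiplies $R$ by $\C_j$. By the index theorem
\begin{equation}\label{equ:dimr}
\dim R(\s_1 , \s_2 , \ell) = \tfrac{1}{2}( d(\s_1) + d(\s_2) ) - \ell (\s_1 - \s_2).
\end{equation}
For $R = \sum_j n_j \C_j$ put $e_t(R) = \prod_j (t+j)^{n_j}$, a rational function of $t$ over $\Z_p$.

\begin{definition}
An element $u \in \Pic$ is a {\em competitor} for $(\s_1 , \s_2 , \ell)$ if $\s_1 + u$ and $\s_2 - u$ are both basic and
\[
\# \{ y \in X^G \; | \; (\ell + 2u)_y \neq \pm \ell_y \} \le u^2 + \ell u.
\]
In particular, a competitor has $u^2 + \ell u \ge 0$.
\end{definition}

\begin{theorem}\label{thm:quad}
Suppose that every competitor for $(\s_1, \s_2, \ell)$ is a character. Suppose also that
\begin{itemize}
\item[(i)]{$\bar d(\s_1 + u) = \bar d(\s_2 - u) = 0$ for every competitor $u$,}
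\item[(ii)]{$\s_1 - \s_2 - \ell$ is not the difference of two basic structures.}
\end{itemize}
Then the following sum over the competitors has no pole at $t=0$:
\begin{equation}\label{equ:quad}
\sum_u \frac{ w(\s_1 + u) \, w(\s_2 - u) }{ e_t( R(\s_1 + u , \s_2 - u , \ell + 2u) ) }.
\end{equation}
In particular, if $0$ is a competitor and there are no others, then $\dim R(\s_1 , \s_2 , \ell)^G \le 0$.
\end{theorem}

We will see in Section \ref{sec:zp} that (i) and (ii) can be omitted.

\section{Monopoles with two spinors}\label{sec:mon}

In this section we construct the moduli spaces used to prove Theorem \ref{thm:quad}. Fix $\s_1 , \s_2$ and $\ell$.

\subsection{The equations}

Let $W_1^{\pm}, W_2^{\pm}$ be the spinor bundles of $\s_1 - \ell$ and $\s_2$, and put $W^\pm = W_1^\pm \oplus W_2^\pm$. Fix invariant spin$^c$-connections on these and an invariant connection on $\ell$. For $l \ge 0$ let $E_l$ be the Hermitian rank $2$ bundle with determinant $\ell$ and $c_2(E_l) = -l$. We call $l$ the {\em level}.

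A {\em configuration} on $E = E_l$ is a tuple $\gamma = (A , a , \Phi_1 , \Phi_2)$. Here $A$ is a unitary connection on $E$ inducing the given connection on $\ell$, $a$ is a coclosed imaginary $1$-form and $\Phi_i$ is a section of $W_i^+ \otimes E$. We write $\Phi = (\Phi_1 , \Phi_2)$. Configurations are of class $L^2_k$ for a fixed large $k$ and are {\em not} required to be $G$-invariant. The gauge group $\mathcal{G}$ consists of the unitary automorphisms of $E$ of determinant $1$. It acts freely where $\Phi \neq 0$. Let $\B_l$ be the space of gauge equivalence classes with $\Phi_1 \neq 0$ and $\Phi_2 \neq 0$. It is a connected Hilbert manifold, and $\pi_1(\B_l) = \pi_0(\mathcal{G})$ is finite since $H^3(X;\Z) = 0$. The group $G$ acts on $\B_l$ by pullback. The torus $T = S^1 \times S^1$ acts by scalar multiplication on $\Phi_1$ and $\Phi_2$. Its first factor, which we call $S$, acts freely.

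Clifford multiplication $\rho$ identifies $\wedge^+ \otimes \mathfrak{u}(E)$ with the Hermitian endomorphisms of $W_i^+ \otimes E$ which are trace-free in the first factor. We normalise $\rho$ so that a twisting curvature $F$ contributes $\rho(F^+)$ to the Weitzenb\"ock formula. Let $\mu(\Phi_i)$ and $q(\Phi_i)$ be the components of $\Phi_i \Phi_i^*$ in $\wedge^+ \otimes \mathfrak{su}(E)$ and $i\wedge^+$ under this identification. Fix a non-zero imaginary harmonic self-dual form $\eta$. It is $G$-invariant. The equations are
\begin{equation}\label{equ:mon}
\begin{aligned}
D_{A+a} \Phi_1 &= 0, & \qquad (F_A^+)_0 &= \mu(\Phi_1) + \mu(\Phi_2), \\
D_A \Phi_2 &= 0, & d^+ a &= h \, q(\Phi_1) + \eta,
\end{aligned}
\end{equation}
where $h$ is the function $|\Phi_2|^2/(1+|\Phi|^2)$. We write them as $\mathcal{F}(\gamma) = 0$, where $\mathcal{F}(\gamma)$ is a section of $\mathcal{E} = (W^- \otimes E) \oplus (\wedge^+ \otimes \mathfrak{u}(E))$. They are $G \times T$-equivariant. Since $\eta$ is not in the image of $d^+$, every solution has $\Phi_1 \neq 0$ and $\Phi_2 \neq 0$.

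Modulo gauge, the linearisation is a compact perturbation of the sum of two Dirac operators, the instanton deformation operator and $d^+$. Its determinant line is therefore trivial over $\B_l$ \cite{don1}, and we fix an orientation. Raising the level by one lowers the real index of the instanton operator by $8$ and raises that of each Dirac operator by $2$. Hence the index at level $l$ is $n_0 - 4l$ for some $n_0$.

\begin{lemma}\label{lem:proper}
There are constants $c , C > 0$ such that, pointwise,
\[
| \mu(\Phi_1) + \mu(\Phi_2) |^2 + h | q(\Phi_1) |^2 \ge c |\Phi|^4 - C.
\]
\end{lemma}
\begin{proof}
Write $\Psi \in \C^2 \otimes \C^2$ as $\lambda_1 f_1 \otimes e_1 + \lambda_2 f_2 \otimes e_2$ in unitary bases, with $\lambda_i \ge 0$. In the corresponding oriented bases of Pauli matrices, $\mu(\Psi)$ is a fixed non-zero multiple of the $3 \times 3$ matrix
\[
\mathrm{diag}( 2\lambda_1\lambda_2 , \, -2\lambda_1\lambda_2 , \, \lambda_1^2 + \lambda_2^2),
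\]
and $|q(\Psi)|$ is a fixed multiple of $|\lambda_1^2 - \lambda_2^2|$. So $\mu(\Psi) = 0$ only if $\Psi = 0$. Also $\det \mu(\Psi)$ never changes sign, and $\det \mu(\Psi)$ and $q(\Psi)$ vanish together only if $\Psi = 0$.

Suppose $\mu(\Phi_1) + \mu(\Phi_2) = 0$. The two determinants are then opposite, so both vanish. If in addition $|\Phi_2| \, |q(\Phi_1)| = 0$, it follows that $\Phi = 0$. Thus the degree $4$ homogeneous function $| \mu(\Phi_1) + \mu(\Phi_2) |^2 + |\Phi_2|^2 |q(\Phi_1)|^2/(2|\Phi|^2)$ is positive for $\Phi \neq 0$. It bounds the left hand side from below when $|\Phi| \ge 1$.
\end{proof}

\subsection{Perturbations}

Consider bundles obtained by tensoring bundles associated to $E$ with fixed bundles on $X$. We call a fibrewise real polynomial map between such bundles {\em natural} if it commutes with $SU(E_y)$ at each point $y$. Natural maps of bounded degree are the sections of a vector bundle which does not depend on the level. For a smooth natural real linear map $\chi : W^+ \otimes E \to E$, set
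\[
s_\chi(\gamma) = (1 + \nabla_A^* \nabla_A)^{-1} \left( \frac{ \chi(\Phi) }{ \sqrt{1 + |\Phi|^2} } \right).
\]
Let $\mathcal{P}$ be the vector space spanned by the maps $\gamma \mapsto \psi( s_\chi(\gamma) )$, where $\psi : E \to \mathcal{E}$ is smooth and natural, linear in its $W^- \otimes E$ component and quadratic in the other. An element $\pt \in \mathcal{P}$ is defined at all levels at once. It is smooth and gauge equivariant, has compact derivative, and vanishes when $\Phi = 0$. Each element lies in a finite dimensional $G \times T$-invariant subspace of $\mathcal{P}$. From now on $V$ always denotes such a subspace.

A non-zero vector of $E_y$ has trivial stabiliser in $SU(E_y)$, and the maps $\psi$ take it to arbitrary vectors of $\mathcal{E}_y$. In the same way $\chi(\Phi)$ is arbitrary wherever $\Phi \neq 0$.

\begin{lemma}\label{lem:span}
If $\Phi$ is not identically zero and $y \in X$, then $s_\chi(\gamma)(y) \neq 0$ for some $\chi$.
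\end{lemma}
\begin{proof}
Otherwise the Green's function of $1 + \nabla_A^*\nabla_A$ with pole at $y$ would vanish on the open set where $\Phi \neq 0$. By unique continuation it would vanish on $X \setminus \{y\}$, which is impossible.
\end{proof}

\subsection{Compactness}

Let $\M^l_V$ be the set of pairs $([\gamma] , \pt)$ at level $l$ with $\pt \in V$ and $\mathcal{F}(\gamma) + \pt(\gamma) = 0$. All such pairs have $\Phi \neq 0$. Set
\[
\overline{\M}_V = \coprod_{l \ge 0} \M^l_V \times Sym^l(X).
\]
To $([\gamma] , \pt , z) \in \overline{\M}_V$ we attach the measure $\kappa$ which is the sum of the Chern--Weil form $c_2(A)$ and the unit masses at the points of $z$. As in \cite[\textsection 4.4]{dk}, a sequence {\em converges} if $\pt$ converges, $\kappa$ converges weakly and, after bundle isomorphisms, $\gamma$ converges in $C^\infty_{loc}$ outside a finite set.

\begin{proposition}\label{prop:compact}
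There is a metrisable topology on $\overline{\M}_V$ in which a sequence tends to a point if and only if each subsequence has a further subsequence converging to it in the above sense. The projection $\overline{\M}_V \to V$ is proper. For each $l$ the union of the levels $\le l$ is open, and level $l$ carries the usual topology of $\M^l_V \times Sym^l(X)$.
\end{proposition}
\begin{proof}
Consider solutions with $\pt$ in a bounded set. The constants below do not depend on the solution or on its level. The maximum principle bounds $s_\chi$ in $L^\infty$, and integration by parts bounds $\nabla_A s_\chi$ in $L^2$. So $\pt(\gamma)$, and hence $D\Phi$, is bounded in $L^\infty$. Put $f = |\Phi|$ and let $m \ge 0$ be even. Pairing the Weitzenb\"ock formula with $f^m \Phi$ and using Lemma \ref{lem:proper} gives
\[
\int f^m \left( |\nabla \Phi|^2 + m|df|^2 + cf^4 - C \right) \le \int \mathrm{Re}\langle D\Phi , D(f^m \Phi) \rangle \le C \int f^m (1 + m|df|).
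\]
Therefore $\int f^m ( |\nabla \Phi|^2 + cf^4 ) \le C'(m+1) \int f^m$. By H\"older's inequality $\Phi$ is bounded in $L^r$ for every $r < \infty$, and $\nabla \Phi$ is bounded in $L^2$. The curvature equations now bound $a$ in $L^r_1$ and $F_A^+$ in $L^r$. The Chern--Weil formula then bounds both $l$ and $\| F_A \|_{L^2}$.

From here the argument is the one for instantons \cite[\textsection 4.4]{dk}. Pass to a subsequence at a fixed level. Outside a finite set $\Delta$ where the curvature concentrates, we have local Coulomb gauges in which $A$ is small in $L^2_1$. In such a gauge $d^*A = 0$ and $d^+A + (A \wedge A)^+$ is bounded in every $L^r$. Smallness of $A$ in $L^4$ gives interior $L^r_1$ bounds, first for $r<4$ and then for all $r$. Bootstrapping in the elliptic system satisfied by $A, a, \Phi$ and the relevant $s_\chi$ gives a subsequence converging in $C^\infty_{loc}(X \setminus \Delta)$. The limit connection has finite energy, so it extends over $\Delta$ as an $L^2_1$ connection \cite{uhl}. The bounds above show that the system holds weakly across $\Delta$, and the same regularity argument shows that the limit $\gamma$ is smooth. By uniqueness of solutions of the equation defining $s_\chi$, the sections $s_\chi$ converge to $s_\chi(\gamma)$. So the limit solves the perturbed equations. Since $F^+$ does not concentrate, the Chern--Weil forms leave a positive integer mass at each point of $\Delta$. Thus any sequence in $\overline{\M}_V$ with $\pt$ bounded has a convergent subsequence. The level can only rise in the limit, and if it does not rise then the convergence is smooth on $X$.

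For the topology, map $\overline{\M}_V$ to a countable product of Banach spaces as follows. Record $\pt$, the measure $\kappa \in L^2_{-3}$ and, as $L^1$ sections of fixed bundles, $a$ and the pairings $\langle s_\chi , \xi \rangle$, $s_\chi \wedge \xi$. Here $\xi$ is one of $\Phi , s_{\chi'}, \nabla_A s_{\chi'}$, and $\chi , \chi'$ run over a countable dense set. By the bounds above, this map takes convergent sequences to convergent sequences. It is also injective. Indeed if $s_\chi(y) \neq 0$, then any vector of $E_y$ is determined by its two pairings with $s_\chi(y)$. So by Lemma \ref{lem:span}, two configurations with the same image are related by a smooth determinant preserving isometry which matches $\Phi$, the $s_\chi$ and the $\nabla_A s_\chi$, and hence the connections. The induced metric has the stated properties.
\end{proof}

\subsection{Split solutions}\label{sec:split}

Let $H \cong \Z_p$ be the subgroup of order $p$ in the second factor of $T$, and set $K = G \times H$. For $\epsilon = \pm 1$ let $K^\epsilon = G \times \{ (\zeta^\epsilon , \zeta) \; | \; \zeta^p = 1 \}$. This is a subgroup of $G \times T$ which is identified with $K$ modulo $S$.

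Let $u \in \Pic$ have $l = u^2 + \ell u \ge 0$, and put $L_1 = \ell + u$, $L_2 = -u$. Then $L_1 \oplus L_2 \cong E_l$. Define the {\em sector} $\B_u^\epsilon \subset \B_l$ to consist of the classes of $G$-invariant configurations on $L_1 \oplus L_2$ such that $A$ is diagonal, $\Phi_1$ takes values in $L_1$, and $\Phi_2$ takes values in $L_1$ if $\epsilon = 1$ and in $L_2$ if $\epsilon = -1$. It is a component of the fixed point set of $K^\epsilon$. The two spinors $\phi_1 , \phi_2$ of such a configuration belong to the pair of equivariant spin$^c$-structures
\[
(\s_1' , \s_2') = \begin{cases} (\s_1 + u , \; \s_2 - u) & \text{if } \epsilon = -1, \\ (\s_1 + u , \; \s_2 + \ell + u) & \text{if } \epsilon = 1. \end{cases}
\]
The quotient $\B_u^\epsilon/S$ is the product of the spaces of irreducible invariant Seiberg--Witten configurations modulo gauge for $\s_1'$ and $\s_2'$. It has the homotopy type of $\mathbb{CP}^\infty \times \mathbb{CP}^\infty$. The solutions of (\ref{equ:mon}) in it form a compact set. By their {\em virtual class} we mean the homology class of the zero set of a small generic perturbation within the sector.

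\begin{lemma}\label{lem:sector}
The virtual class is the product of the classes of the invariant Seiberg--Witten moduli spaces of $\s_1'$ and $\s_2'$. In particular it is zero mod $p$ unless both are basic.
\end{lemma}
\begin{proof}
Write $A = A_0 + \mathrm{diag}(b,-b)$ with $b$ coclosed, and put $a_1 = a+b$, $a_2 = \epsilon b$, $q_i = q(\Phi_i)$. The equations become $D_{a_i} \phi_i = 0$ and
\[
\begin{pmatrix} d^+ a_1 \\ d^+ a_2 \end{pmatrix} = \begin{pmatrix} 1+h & \epsilon \\ \epsilon & 1 \end{pmatrix} \begin{pmatrix} q_1 \\ q_2 \end{pmatrix} + \begin{pmatrix} \eta_1 \\ \eta_2 \end{pmatrix}
\]
for some fixed invariant forms $\eta_i$. Deform the matrix linearly to the identity, moving $(\eta_1 , \eta_2)$ along a generic path at the same time. The inequality of Lemma \ref{lem:proper} persists by convexity, so the parametrised solution space is compact. If $\phi_1$ or $\phi_2$ vanishes identically, then the column of the matrix belonging to the other spinor is constant and non-zero. So a certain non-trivial linear combination of the harmonic parts of $\eta_1 , \eta_2$ vanishes. This has codimension $3$ and does not occur along a generic path. At the end of the deformation we have two uncoupled Seiberg--Witten equations.
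\end{proof}

\subsection{Enlarging the space of perturbations}

Let $\B$ be either some $\B_l$ or some sector $\B_u^\epsilon$. Let $M_V(\B)$ be the set of solutions $([\gamma] , \pt)$ with $[\gamma] \in \B$, where $\pt \in V$ in the first case and $\pt \in V^{K^\epsilon}$ in the second. Let $N_V(\B) \subseteq M_V(\B)$ be the open set of {\em regular} points, where the linearisation in $(\gamma , \pt)$ is onto. For a sector we mean the $K^\epsilon$-invariant part of the linearisation. Then $N_V(\B)$ is a finite dimensional oriented manifold.

\begin{lemma}\label{lem:lift}
Any compact subset of $M_V(\B)$ lies in $N_{V'}(\B)$ for some $V' \supseteq V$. Moreover the projections to $\B$ induce isomorphisms $\varinjlim_V \pi_i( N_V(\B) ) \cong \pi_i(\B)$ for all $i \ge 0$.
\end{lemma}
\begin{proof}
We treat $\B = \B_l$. For a sector one averages the perturbations over $K^\epsilon$ throughout. Given a compact subset of $\B$, Lemma \ref{lem:span} provides $\chi_1 , \dots , \chi_m$ such that the $s_{\chi_i}(\gamma)$ have no common zero for $[\gamma]$ in a neighbourhood $O$ of this subset. Let $\mathcal{Q}$ be the Hilbert space of tuples $(\psi_1 , \dots , \psi_m)$ of class $L^2_{k-1}$. For $[\gamma] \in O$, the map $(\psi_i) \mapsto \sum_i \psi_i( s_{\chi_i}(\gamma) )$ takes $\mathcal{Q}$ onto $L^2_{k-1}(\mathcal{E})$. The cokernels are finite dimensional and regularity is open, so the first claim follows.

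The second claim is the filtration argument of \cite{et}. Suppose a disc in $\B$ is given, together with a lift of its boundary to $N_V$, and choose $O$ to contain the disc. The solutions over $O$ with perturbation in $V \oplus \mathcal{Q}$ form a Hilbert manifold $\mathcal{N}$ which is an affine bundle over $O$. So the lift extends to a disc in $\mathcal{N}$. Choose increasing finite dimensional spaces $Q_j \subset \mathcal{Q}$ of smooth elements with dense union, and let $\pi_j : \mathcal{N} \to \mathcal{Q}/Q_j$ be the projection. Along the lifted disc $\pi_j \to 0$ uniformly. Since $\mathcal{N} \to \mathcal{Q}$ is Fredholm, for large $j$ the derivative of $\pi_j$ along the disc has a right inverse bounded independently of $j$. The implicit function theorem moves the disc, relative to its boundary, into the regular part of $\pi_j^{-1}(0)$. This maps to $N_{V'}$ when $V'$ contains $V$ and the image of $Q_j$.
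\end{proof}

\section{Localisation}\label{sec:loc}

In this section we prove Theorem \ref{thm:quad}. We use \v{C}ech cohomology. Let $Z_V$ be the quotient by $S$ of the open subset of $\overline{\M}_V$ on which $\Phi_1 \neq 0$ and $\Phi_2 \neq 0$. It is a locally compact metrisable $K$-space. For $V=0$ it is a compact space $Z$.

If $V \subseteq V'$, then $Z_V$ is the zero set of the tautological section of an oriented vector bundle on $Z_{V'}$ with fibre $V'/V$. Extending a class to a neighbourhood and multiplying by the pullback of the Thom class gives a Gysin map
\[
H^*_c( Z_V ) \to H_c^{* + \dim (V'/V)}( Z_{V'} ).
\]
The same construction applies to Borel constructions and to locally closed subsets. It is induced by a morphism of complexes of sheaves, so it is compatible with the exact sequence of a closed subset and its complement. On regular points it is Poincar\'e dual to the map in homology induced by inclusion.

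\subsection{Integration}

Let $\mathbb{S} = S^{2N+1} \times S^{2N+1}$, $N \ge 1$, with its standard free action of $K$, and let $B = \mathbb{S}/K$. Put $n_V = \dim B + n_0 - 1 + \dim V$ and
\[
\HH_i = \varinjlim_V H_c^{n_V - i}( \mathbb{S} \times_K Z_V ; \Z).
\]
Define $\HH_i(l)$ and $\HH_i(\le l)$ in the same way, using only the indicated levels. Note that every level has expected dimension $n_V$, because the $4l$ dimensions lost by the index are regained in $Sym^l(X)$. Nevertheless we can integrate.

\begin{lemma}\label{lem:int}
There is a homomorphism $\HH_0 \to \Z$ which is ordinary integration on classes supported in the regular part of level $0$.
\end{lemma}
\begin{proof}
Fix $l$. By the first part of Lemma \ref{lem:lift}, the non-regular points contribute nothing to the direct limit $\HH_i(l)$. On the regular part, the diagonals of $Sym^l(X)$ have codimension at least $4$, so for $i \le 1$ we may remove them. What remains is an oriented manifold of dimension $n_V$. Poincar\'e duality and the second part of Lemma \ref{lem:lift} give
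\[
\HH_i(l) \cong H_i\left( \mathbb{S} \times_K ( \B_l/S \times C_l(X) ) ; \Z \right) \quad \text{for } i \le 1,
\]
where $C_l(X)$ is the space of $l$-element subsets of $X$. The space on the right is connected and has finite fundamental group. So $\HH_i(l) = 0$ for $i<0$, $\HH_0(l) \cong \Z$ and $\HH_1(l)$ is finite. The exact sequence
\[
\HH_1(l) \to \HH_0( \le l-1) \to \HH_0( \le l) \to \HH_0(l) \to 0
\]
now shows that any homomorphism $\HH_0(\le l-1) \to \Z$ extends to $\HH_0(\le l)$. Start with integration on $\HH_0(0)$ and pass to the limit over $l$.
\end{proof}

The proof also shows that $\HH_{-1} = 0$, so this homomorphism can be reduced mod $p$. Using Poincar\'e duality on $B$ we obtain $H^*(B ; \Z_p)$-linear maps
\begin{equation}\label{equ:push}
\pi_* : H^*_c( \mathbb{S} \times_K Z_V ; \Z_p) \to H^*(B ; \Z_p)
\end{equation}
which are integration over the fibre on classes supported in the regular part of level $0$.

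\subsection{The fixed points of $G$}

A $G$-fixed point of $Z$ is an $S$-orbit on which $G$ acts by a character, and this character is locally constant. Consider the fixed points for which it is trivial. For such a point $([\gamma] , z)$ there is a unique lift of the action to $E_l$ which preserves $\gamma$ and induces the given action on $\ell$. Let $y \in X^G$ have tangent weights $(\alpha , \beta)$. Let $\pm \lambda$ be the difference of the two weights of $E_l$ at $y$, let $m$ be the multiplicity of $y$ in $z$, and define
\[
\omega_y = \lambda^2 - 4m \alpha \beta \in \Z_p.
\]
Along a fixed surface we have $\alpha\beta = 0$, and $\omega_y$ is independent of $y$. So there are only finitely many distinct functions $\omega_y$.

\begin{lemma}
Each $\omega_y$ is locally constant.
\end{lemma}
\begin{proof}
Suppose $([\gamma_n] , z_n) \to ([\gamma] , z)$. By their uniqueness, the lifted actions converge away from a finite set. This proves the claim if $y$ lies on a fixed surface. Suppose $y$ is isolated, and take a small invariant ball about $y$. For large $n$ we can average the identification of the two bundles over the boundary of the ball to make it equivariant. Gluing the two copies of the ball gives an equivariant bundle on $S^4$. Its second Chern number $c$ is $m$ minus the number of points of $z_n$ in the ball, so $c = m - m_n \pmod p$. The localisation formula on $S^4$ gives $4c\alpha\beta = \lambda^2 - \lambda_n^2$, as required.
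\end{proof}

Let $Z' \subseteq Z^G$ be the open and closed subset on which the character is trivial and $\omega_y = \ell_y^2$ for all $y \in X^G$.

Suppose that a point of $Z'$ is also fixed by $H$. Then $A$ has a parallel automorphism with distinct eigenvalues, and each $\Phi_i$ lies in an eigenbundle. So $[\gamma]$ lies in a sector $\B_u^\epsilon$, and $\lambda = (\ell + 2u)_y$ at each $y \in X^G$. Since $z$ has $u^2 + \ell u$ points, we have $(\ell + 2u)_y = \pm \ell_y$ with at most $u^2 + \ell u$ exceptions. If $\s_1'$ and $\s_2'$ are both basic, then $\epsilon = -1$ by hypothesis (ii), and so $u$ is a competitor. Conversely a competitor is by assumption a character, so its sector is at level $0$ and all solutions in it belong to $Z'$. Let $C$ be the set of solutions in the sectors $\B_u^{-1}/S$ with $u$ a competitor. We have shown that $(Z')^K \setminus C$ lies over finitely many sectors, each with virtual class zero mod $p$ by Lemma \ref{lem:sector}.

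\subsection{Proof of Theorem \ref{thm:quad}}

We use coefficients in $\Z_p$. The ring $H^*(BK)$ is a free module over $\Z_p[v,x]$, where $v,x$ are the first Chern classes of the standard characters of $G$ and $H$. We apply the localisation theorem \cite[III.3]{die} twice. For compact supports it is applied to one point compactifications.

First invert the linear forms $jv + ix$ with $j \neq 0$. Restriction from $Z$ to $Z^G$ then becomes an isomorphism. Hence there are a product $\sigma$ of such forms and a homogeneous class $\theta \in H^*_K(Z)$ which restricts to $\sigma$ on $Z'$ and to zero on $Z^G \setminus Z'$. Let $\theta_V \in H^*_{K,c}(Z_V)$ be its image under the Gysin map.

The restriction of $\theta_V$ to $Z_V^K$ is a sum of contributions from the sectors $\B = \B_u^\epsilon$ which meet $Z'$. The part of $Z_V^K$ over such a sector is $(M_V(\B)/S) \times Sym^l(X)^G$. The contribution is the product of four factors:
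\begin{itemize}
\item{the class $\sigma$,}
\item{the characteristic function of an open and closed subset of $Sym^l(X)^G$,}
\item{the Euler class of the bundle with fibre $V/V^{K^\epsilon}$,}
\item{the image of $1$ under the Gysin map into $H^*_c( M_V(\B)/S )$.}
\end{itemize}
For large $V$, the last factor is supported in the manifold $N_V(\B)/S$ and is Poincar\'e dual to a class mapping to the virtual class in $H_*(\B/S)$. If the virtual class is zero, then by Lemma \ref{lem:lift} this factor vanishes once $V$ is large enough. Fix $V$ so large that this happens for all the sectors meeting $(Z')^K \setminus C$, and so that $C$ lies in the regular part $U$ of level $0$ of $Z_V$. Then $\theta_V |_{Z_V^K} = \sigma \tau$, where $\tau \in H^*_{K,c}(U^K)$ is the Gysin image of $1 \in H^0_K(C)$.

Now invert all non-zero linear forms and apply the localisation theorem to $U$ and to $Z_V$. We obtain a non-zero homogeneous $f \in \Z_p[v,x]$ and a class $\xi \in H^*_{K,c}(U)$ such that $\xi |_{U^K} = f \sigma \tau$ and such that the extension of $\xi$ by zero equals $f \theta_V$. The fixed point formula on the oriented manifold $U$ gives
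\[
\int_U \xi = f \sigma \Theta, \qquad \text{where} \quad \Theta = \int_{U^K} \frac{\tau}{e_K(\mathcal{V})}
\]
and $\mathcal{V}$ is the normal bundle of $U^K$. Choose $N$ so large that $H^*(BK) \to H^*(B)$ is an isomorphism in all the degrees involved. By (\ref{equ:push}) we have $\int_U \xi = f \pi_*(\theta_V)$. Cancelling $f$, we find that $\sigma \Theta$ lies in $H^*(BK)$.

It remains to compute $\Theta$. Let $u$ be a competitor. By (i) and Lemma \ref{lem:sector}, its virtual class is zero-dimensional, of degree $\rSW(\s_1 + u) \rSW(\s_2 - u)$. Its contribution to $\Theta$ is this number divided by the Euler class of the moving part of the index of the linearisation. The diagonal spinors contribute the moving parts of $D(\s_1 + u)$ and $D(\s_2 - u)$. The diagonal $1$-forms contribute nothing, since $G$ is trivial on $H^+(X)$. An element $\zeta \in H$ acts through $(\zeta^{-1} , \zeta) \in T$ combined with the gauge transformation $\mathrm{diag}(\zeta , \zeta^{-1})$. So it acts with weights $-2,2,2$ on the remaining fields, which take values in $W_1^+ \otimes L_2$, $W_2^+ \otimes L_1$ and $\wedge^1 \otimes Hom(L_2 , L_1)$. After conjugating the first of these, their index is $R(\s_1 + u , \s_2 - u , \ell + 2u)$, with $H$ acting with weight $2$.

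These complex structures and the orientations of the two Seiberg--Witten problems orient the determinant line over the whole space of split configurations on $L_1 \oplus L_2$, invariant or not. That space is connected, and it is the same for all $u$ because the competitors are characters. So these orientations differ from the chosen one by a sign independent of $u$. Hence on setting $v=1$ and $2x = t$, the rational function $\Theta$ becomes (\ref{equ:quad}) up to sign. Since $\sigma \Theta$ is a polynomial and $\sigma$ does not vanish at $t=0$, the theorem follows. \qed

\section{$\Z_p$-actions}\label{sec:zp}

In this section we remove the auxiliary hypotheses from Theorem \ref{thm:quad} and then prove Theorem \ref{thm:zp}.

\subsection{Blowing up free orbits}

\begin{lemma}\label{lem:simple}
Every basic structure has $\bar d = 0$.
\end{lemma}
\begin{proof}
Suppose the maximum of $\bar d$ over basic structures is $2m > 0$. Among those attaining it, choose $\s$ such that $c_1(\s)$ is a vertex of the convex hull of their first Chern classes. Blow up $m+1$ free orbits, with classes $e_0 , \dots , e_m$ and $\mathbf{e} = \sum e_i$. By (\ref{equ:blowsw}), $\hat\s' + \sum k_i e_i$ is basic if and only if $\s'$ is basic and $\sum k_i(k_i - 1) \le \bar d(\s')$. Now $k(k-1) \ge 2(k-1)$, with equality only for $k=1,2$. So a basic structure has $\sum (k_i - 1) \le m$. Equality holds if and only if $\bar d(\s') = 2m$, one $k_i$ equals $1$ and the others equal $2$. In that case the structure has $\bar d = 0$.

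Take $\s_1 = \hat\s + 2\mathbf{e} - e_1$, $\s_2 = \hat\s + 2\mathbf{e} - e_0$ and $\ell = e_0 + M\mathbf{e}$, with $M$ so large that (ii) holds. If $\s_1 + u$ and $\s_2 - u$ are basic, then both give equality above. By the choice of $\s$, it follows that $u = j$ or $u = j + e_1 - e_0$ for a character $j$. In the second case $u^2 + \ell u = -p < 0$. In the first case $u^2 + \ell u = 0$, while $(\ell + 2u)_y = 2j$ and $\ell_y = 0$ at any fixed point. So $0$ is the only competitor, and Theorem \ref{thm:quad} gives $\dim R(\s_1 , \s_2 , \ell)^G \le 0$.

On the other hand $\ell$ is trivial near the fixed point set. So by the Lefschetz formula $R(\s_1 , \s_2 , \ell) - R(\s_1 , \s_2 , 0)$ is a multiple of the regular representation. By (\ref{equ:dimr}) its dimension is $-\ell(e_0 - e_1) = p$. Since $\dim R(\s_1 , \s_2 , 0)^G = 2+2-4 = 0$, we get $\dim R(\s_1 , \s_2 , \ell)^G = 1$, a contradiction.
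\end{proof}

\begin{corollary}\label{cor:quad}
Theorem \ref{thm:quad} holds without hypotheses (i) and (ii).
\end{corollary}
\begin{proof}
Hypothesis (i) is automatic by Lemma \ref{lem:simple}. Blow up one free orbit. The basic structures are now the $\hat\s$ and $\hat\s + e$ with $\s$ basic. So the triple $(\hat\s_1 , \hat\s_2 , \ell + 2e)$ satisfies (ii) and has the same competitors as $(\s_1 , \s_2 , \ell)$. The representations $R$ are unchanged, by (\ref{equ:dimr}) and the Lefschetz formula. Hence the sum (\ref{equ:quad}) is unchanged.
\end{proof}

\subsection{The Dirac index}

For the rest of this section $X$ is as in Theorem \ref{thm:zp}. Since $p$ is odd, the action lifts uniquely to the spin structure. Let $\s_0$ be the resulting equivariant spin$^c$-structure. It is the only self-conjugate one.

\begin{proposition}\label{prop:index}
$\s_0$ is basic, it is the only basic structure with $d \ge 0$, and $D(\s_0) = 2\C_0$.
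\end{proposition}
\begin{proof}
By (\ref{equ:loc}) some lift of the spin structure is basic. So the maximum $\delta$ of $d$ over basic structures is non-negative. Let $\Pi$ be the convex hull of the first Chern classes of the basic structures with $d = \delta$. Let $\s_1 , \s_2$ be basic structures whose first Chern classes are the same vertex of $\Pi$, and let $\ell$ be a character. A competitor $u$ has $u^2 \ge 0$, and
\[
d(\s_1 + u) + d(\s_2 - u) = 2\delta + 2u^2.
\]
So both terms on the left equal $\delta$, and $u$ is a character because we are at a vertex. The condition on weights then gives $u = 0$ or $u = -\ell$.

Suppose that $\s_1 \neq \s_2$, and take $\ell = \s_1 - \s_2$. Both $0$ and $-\ell$ are competitors. Their representations are $R = \overline{D(\s_2)} + D(\s_1) - 4\C_\ell$ and $\overline{R}$. Since $\dim R = \delta$ is even, (\ref{equ:quad}) equals
\[
w(\s_1) w(\s_2) \left( e_t(R)^{-1} + e_{-t}(R)^{-1} \right).
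\]
By Lemma \ref{lem:simple} we have $\dim R^G = 4$, so this has a pole of order $4$ at $t=0$. This contradicts Corollary \ref{cor:quad}. Thus there is exactly one basic structure $\s$ over each vertex.

Now take $\s_1 = \s_2 = \s$. For every character $\ell$, the only competitor is $0$. So every weight has multiplicity $\le 0$ in $R(\s , \s , 0) = \overline{D(\s)} + D(\s) - 4$. Its dimension is $\delta \ge 0$, so it vanishes and $\delta = 0$. By (\ref{equ:loc}), the spin$^c$-structure underlying $\s$ has $SW \neq 0 \pmod p$, so it is the spin structure. Hence $\Pi = \{0\}$, and $\s$ is the only basic structure with $d \ge 0$. It is therefore self-conjugate. So $\s = \s_0$ and $2D(\s_0) = 4$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:zp}}

Let $y$ be a fixed point with weights $(\alpha , \beta)$, where $\beta \neq 0$. We allow $\alpha = 0$, which is the case of a fixed surface. Suppose for a contradiction that $\alpha + \beta \neq 0$. Blow up at $y$ and use the notation of Section \ref{sec:blow} for $\s = \s_0$. Since $\s_0$ has trivial determinant, $2\nu = -\alpha - \beta$. In particular $\nu \neq 0$. Put
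\[
k = \begin{cases} -1 & \text{if } \alpha \neq 0, \\ (p-1)/2 & \text{if } \alpha = 0, \end{cases} \qquad \s_1 = \hat\s_0 - ke, \quad \s_2 = \hat\s_0, \quad \ell = 2e + 2\nu.
\]
If $\alpha = 0$ then $\nu = k\beta$, so the trivial representation occurs in $\C_\nu J_{k+1}$ but not in $\C_\nu J_k$. By (\ref{equ:blow}) and (\ref{equ:blowsw}), $\s_1$ and $\s_2$ are basic in both cases, and $\s_1 - e$ is not basic when $\alpha = 0$.

We claim that $0$ is the only competitor. Let $u = u_0 + me$ be one, where $u_0$ is pulled back from $X$. Then $\s_0 + u_0$ is basic. By Proposition \ref{prop:index} and the evenness of the intersection form, either $u_0 = 0$ or $u_0^2 \le -2$. Since
\[
0 \le u^2 + \ell u = u_0^2 + 1 - (m+1)^2,
\]
we get $u_0 = 0$ and $m \in \{0,-1,-2\}$. The exceptional sphere contains two fixed points $y_1 , y_2$ at which $e$ has weights $\alpha , \beta$. At these points $\ell$ has weights $\pm(\alpha - \beta)$.

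If $m = -2$, then $u^2 + \ell u = 0$. But $(\ell + 2u)_{y_2}^2 - \ell_{y_2}^2 = 8\beta(\alpha + \beta) \neq 0$, so $u$ is not a competitor.

If $m=-1$, then $\s_1 - e$ is basic, so $\alpha \neq 0$. Here $u^2 + \ell u = 1$. But $(\ell + 2u)_{y_i}^2 - \ell_{y_i}^2 = 4\alpha\beta \neq 0$ at both $y_1$ and $y_2$, so again $u$ is not a competitor. This proves the claim.

By Corollary \ref{cor:quad}, $R = R(\s_1 , \s_2 , \ell)$ has $\dim R^G \le 0$. Let us compute it. On a K\"ahler surface $-I(L)$ is the sum of the holomorphic Euler characteristic of $L$ and the conjugate of that of $L^{-1}$. So excision and (\ref{equ:blow}) give
\[
I(2e) = -4 + \C_{\alpha + \beta} + \overline{J}_2 = -4 + (1 + \C_\alpha)(1 + \C_\beta).
\]
Using (\ref{equ:blow}) again, together with $D(\s_0) = 2$, we find
\[
R = (1 + \C_{-\alpha})(1 + \C_{-\beta}) - \C_\nu \overline{J}_{k+2} - \C_{-\nu}.
\]
If $\alpha \neq 0$, then $\overline{J}_{k+2} = 1$ and $\dim R^G = 1$. If $\alpha = 0$, the first term contains the trivial representation twice. The weights of the second are $(k+j)\beta$ for $i+j \le k+1$, and only $(i,j) = (0,k+1)$ gives zero. So again $\dim R^G = 1$. This contradiction proves the theorem. \qed

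\section{Arbitrary finite groups}\label{sec:groups}

In this section $X$ is a $K3$ surface, $\Lambda = H^2(X;\Z)$ and $G$ is any finite group acting on $X$. It preserves the orientation of $X$, as the signature is non-zero, and the orientation of $H^+(X)$ \cite{don2}. As before $G_0$ is the kernel of $G \to SO(H^+(X))$.

\subsection{Fixed points}

Bryan \cite{bry} proved that an involution in $G_0$ has exactly $8$ fixed points and lifts to an involution of the spin structure. Together with Theorem \ref{thm:zp}, this shows that every $g \in G_0 \setminus \{1\}$ has isolated fixed points. If $\vartheta_y , \vartheta'_y$ are the rotation angles at $y$, then (\ref{equ:eight}) reads
\begin{equation}\label{equ:cot}
\sum_{y \in X^g} \left( 1 - \cot( \vartheta_y/2) \cot( \vartheta'_y/2) \right) = 8.
\end{equation}
The summand is $\csc^2(\vartheta_y/2)$ if $\vartheta_y + \vartheta_y' = 0$ and is zero if $\vartheta_y + \vartheta'_y = \pi$. Call $g$ {\em special} if $\vartheta_y + \vartheta'_y = 0$ at each fixed point. The mean of $\csc^2(\pi j/n)$ over $j$ coprime to $n$ is $8/\varepsilon(n)$. So averaging (\ref{equ:cot}) over the generators of $\langle g \rangle$ shows that a special element of order $n$ has $\varepsilon(n)$ fixed points. Elements of prime order are special.

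\begin{lemma}\label{lem:two}
If $g \in G_0$ has order $2^k > 1$, then $g$ has a lift to the spin structure which acts trivially on the positive spinors at every fixed point. In particular $g$ is special.
\end{lemma}
\begin{proof}
We use induction on $k$. Let $h$ be the lift of $g^2$ given by the inductive hypothesis, or $h=1$ if $k=1$. Let $\tilde g$ be a lift of $g$, so $\tilde g^2 = \pm h$. If the sign were negative, then $\vartheta_y + \vartheta'_y = \pi$ at every fixed point, contradicting (\ref{equ:cot}). So $\tilde g$ acts on the positive spinors at each $y \in X^g$ by a sign $\epsilon_y$, and $g$ is special.

Let $D$ be the Dirac index. For odd $j$, the trace of $\tilde g^j$ on $D$ is $\frac{1}{4} \sum_y \epsilon_y \csc^2( j\vartheta_y/2)$. A lift is determined by its action at one fixed point, so the non-trivial powers of $h$ are the lifts given by the inductive hypothesis. By (\ref{equ:cot}) all powers of $h$ have trace $2$ on $D$. Averaging over $\langle \tilde g \rangle$, the invariant part of $D$ has dimension $1 + |X^g|^{-1} \sum_y \epsilon_y$. This is an even integer because $D$ is quaternionic. So the $\epsilon_y$ are all equal, and one of $\pm \tilde g$ is the required lift.
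\end{proof}

\begin{lemma}\label{lem:psquare}
$G_0$ has no element of order $p^2$, where $p$ is an odd prime.
\end{lemma}
\begin{proof}
Suppose $g$ has order $p^2$, and let $H = \langle g^p \rangle$. The quotient $X/H$ has $24/(p+1)$ singular points, of type $A_{p-1}$. Let $Y$ be its minimal resolution, formed in complex coordinates in which the action of $\langle g \rangle$ is linear. Then $Y$ is simply connected and spin, with $b_+(Y) = 3$ and $\chi(Y) = 24$. So it is a homotopy $K3$ surface. The group $\langle g \rangle/H$ acts on $Y$, trivially on $H^+(Y)$.

Both $Y$ and the orbifold $X/H$ are obtained from the same manifold by attaching pieces with $b_1 = b_+ = 0$ along lens spaces. Lens spaces have positive scalar curvature, so the usual gluing theorem applies (\cite[\textsection 8]{fs}, \cite[Chapter 4]{nic}). It says that a spin$^c$-structure $\s_Y$ on $Y$ of non-negative expected dimension has $SW(Y , \s_Y) = \pm \rSW(\s)$, where $\s$ is the $H$-equivariant spin$^c$-structure on $X$ which agrees with $\s_Y$ on the common part. Write $c_1(\s_Y) = c' + c''$, where $c''$ lies in the rational span of the exceptional curves and $c'$ is orthogonal to them. Then $c'$ pulls back to $c_1(\s)$, and $c_1(\s)^2/p = (c')^2 \ge c_1(\s_Y)^2 \ge 0$. If $SW(Y,\s_Y) \neq 0 \pmod p$, then Proposition \ref{prop:index} gives $\s = \s_0$. So $c' = 0$, and then $c'' = 0$ by negative definiteness. Conversely the spin structure of $Y$ corresponds to $\s_0$. Thus $Y$ satisfies the hypothesis of Theorem \ref{thm:zp}.

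Let $y \in X^g$. The form $dz_1 \wedge dz_2$ near $y$ descends to a nowhere vanishing holomorphic $2$-form near the exceptional set over $y$. The element $g$ has a fixed point in this exceptional set. By Theorem \ref{thm:zp} for $Y$, it therefore preserves the form. So $g$ is special and has $\varepsilon(p^2) = 24/(p^2+p)$ fixed points. This forces $p=3$ and $|X^g| = 2$. But $X^g$ is the fixed point set of a $\Z_3$-action on the six points of $X^H$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
By the above, every element of $G_0$ of prime power order is special. Stabilisers are generated by such elements, so they lie in $SU(2)$ and every $g \neq 1$ is special. If $g$ has order $n$, then it has $\varepsilon(n)$ fixed points. A single fixed point would have $2\cos \vartheta_y = 3/2$ by (\ref{equ:cot}), which is not an algebraic integer. So $\varepsilon(n)$ is an integer $\ge 2$, which gives $n \le 9$ or $n=11$. Lemma \ref{lem:psquare} excludes $9$. For $n=11$, the Lefschetz formula gives $\dim H^*(X;\Q)^g = (24 + 10 \cdot 2)/11 = 4$. But this space contains $H^0$, $H^4$ and a positive $3$-plane.
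\end{proof}

By the Lefschetz formula, the character of $G_0$ on $H^*(X;\Q)$ takes the value $\varepsilon(n)$ on elements of order $n$, where $\varepsilon(1) = 24$. It therefore depends only on the abstract group $G_0$.

\subsection{Roots}

A {\em root} is a class in $\Lambda$ of square $-2$. We use the following form of the Torelli theorem and the surjectivity of the period map \cite[VIII]{bhpv}. Suppose a finite subgroup of $O(\Lambda)$ preserves an oriented positive $2$-plane and fixes a positive vector orthogonal to it, and suppose that no root is orthogonal to both. Then the subgroup is induced by a holomorphic action on a $K3$ surface. The action is symplectic if the plane is fixed pointwise.

\begin{proof}[Proof of Theorem \ref{thm:int}]
Let $P$ be a $G$-invariant positive $3$-plane in $\Lambda \otimes \mathbb{R}$, and let $\omega \in P$ be a non-zero invariant vector. The roots orthogonal to $P$ form a finite root system. Let $W \subset O(\Lambda)$ be its Weyl group, choose a Weyl chamber, and let $\varrho$ be the sum of the positive roots. For $g \in G$, let $g'$ be the unique element of $Wg$ which preserves the chamber. Then $g \mapsto g'$ is a homomorphism onto a group $G'$ which preserves $P$ and fixes $\omega$ and $\varrho$. Its kernel consists of the elements acting through $W$, and so is a normal subgroup of $G_0$.

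Suppose the kernel contains an involution $\iota$. It acts non-trivially on $\Lambda$, since its Lefschetz number is $8$. An involution in a Weyl group is a product of commuting reflections, so $\iota\delta = -\delta$ for some root $\delta$. As $X^\iota$ is finite and non-empty, $\Lambda$ is a sum of trivial and regular $\Z[\iota]$-modules \cite[Proposition 2.4]{ed2}. Hence $\delta = x - \iota x$ for some $x \in \Lambda$. Represent $x$ by a generic surface avoiding the fixed points. Its intersections with its image occur in pairs, so $x \cdot \iota x$ is even. Then $\delta^2 = 2(x^2 - x \cdot \iota x)$ is divisible by $4$, which is false. So the kernel has odd order, and it is trivial by hypothesis.

Apply the Torelli theorem to $G' \cong G$, the plane $P \cap \omega^\perp$ and the vector $\omega + s\varrho$ for small $s>0$. No root is orthogonal to both, for all but countably many $s$. This gives the holomorphic action.

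If $G = G_0$, then this action is symplectic, so $\Lambda^G$ and $\Lambda^{G'}$ have the same rank by the character formula. Choose $P$ generically in $\Lambda^G \otimes \mathbb{R}$, so that every root orthogonal to $P$ is orthogonal to $\Lambda^G$. Then $\Lambda^{G'}$ contains $\Lambda^G \oplus \Z\varrho$. So $\varrho = 0$, the root system is empty, and $G$ acts on $\Lambda$ exactly as $G'$ does.
\end{proof}

\subsection{Normal subgroups of odd order}

We will use that $PSL(2,7)$, $S_5$, $\Z_3^2 \rtimes D_8$, $\Z_3^2 \rtimes Q_8$ and $(S_4 \times S_4) \cap A_8$ are Mukai groups \cite{muk}. Here $D_8$ has order $8$. The last group contains $\Z_3 \rtimes S_4$, where $S_4$ acts by the sign.

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
Let $G = G_0$. By the character formula it suffices to show that $G$ is a Mukai group. If $p$ is odd, then a non-trivial Sylow $p$-subgroup has exponent $p \le 7$. Averaging the character over it shows that its order divides $24 - \varepsilon(p)$. So the odd Sylow subgroups are contained in $\Z_3^2$, $\Z_5$ and $\Z_7$. In particular subgroups of odd order are solvable. By Theorem \ref{thm:int} we may then assume that, for some odd $p$, the largest normal $p$-subgroup $N$ is non-trivial. Let $C$ be its centraliser. Recall that elements have order at most $8$, that abelian subgroups of $SU(2)$ of finite order are cyclic, and that $-1$ is the only involution in $SU(2)$.

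Suppose $p = 5$ or $7$. Then $C = N$, so $G \subseteq \Z_p \rtimes \Z_{p-1}$. For $p=5$ this lies in $S_5$. For $p=7$, an involution would fix one of the three points of $X^N$ and so would commute with $N$. Hence $G \subseteq \Z_7 \rtimes \Z_3 \subset PSL(2,7)$.

Suppose $p=3$. A subgroup $\Z_3^2$ cannot centralise an involution, since it would fix one of its $8$ fixed points. So if $N = \Z_3^2$, then $C = N$ and $G = N \rtimes Q$, where $Q$ lies in the semidihedral Sylow $2$-subgroup of $GL(2,3)$. The group $\Z_3^2 \rtimes \Z_8$ does not occur, because its invariants in $H^*(X;\Q)$ would have dimension
\[
(24 + 8 \cdot 6 + 9 \cdot 8 + 18 \cdot 4 + 36 \cdot 2)/72 = 4.
\]
So $Q$ lies in $D_8$ or $Q_8$, as required.

Finally let $N = \Z_3$. Then $C$ has no elements of order $4$, $5$ or $7$. Each involution in $C$ fixes $\varepsilon(6) = 2$ of the six points of $X^N$, and different involutions fix disjoint pairs. So $C$ has $0$, $1$ or $3$ involutions. Three involutions cannot generate $S_3$, as its subgroup of order $3$ would be normal in $G$ and different from $N$. By the maximality of $N$ it follows that $C = N \times C'$, where $C'$ is $1$, $\Z_2$, $\Z_2^2$ or $A_4$. The extension of $G/N$ by $N$ splits by Gasch\"utz's theorem, since it splits over a Sylow $3$-subgroup. It is now enough to embed $G/N$ in $S_4$ so that $C/N$ is the preimage of $A_4$. This is clear if $G = C$ or if $|C'| \le 2$.

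In the remaining case, a Sylow $2$-subgroup $Q$ has order $8$ and contains the three involutions of $C$. If $Q$ were abelian, it would preserve each of the three pairs. The stabiliser in $Q$ of a point in a pair would be cyclic of order at least $4$. So all three involutions would be squares in $Q$, which is impossible. Hence $Q \cong D_8$, and $G/N$ is $D_8$ or $S_4$. Thus $G \subseteq \Z_3 \rtimes S_4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
The exact sequence is given by Theorem \ref{thm:main} (2). The action on $\Lambda$ is faithful because $\varepsilon(n) \neq 24$ for $n>1$. Suppose $g$ rotates $H^+(X)$ with order $n > 1$. Its eigenvalues on $\Lambda$ include $1$ and all primitive $n$-th roots of unity. So $\varphi(n) \le 21$, which gives $n \le 66$ and $|G/G_0| \le 132$. It also shows that prime orders are at most $19$, and all of these are realised by automorphisms \cite{ast}. A non-abelian simple group is either a subgroup of $SO(3)$ or a Mukai group. So it is one of $A_5$, $A_6$, $PSL(2,7)$, each of which acts \cite{muk}.
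\end{proof}

\end{document}
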